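\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm,stmaryrd}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\sem}[1]{\llbracket #1\rrbracket}

\title[Sharp regularisation of multiplicative SDEs]{The sharp threshold for regularisation\\ of multiplicative SDEs by additive noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

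\begin{abstract}
We study the equation $\dd x=b(x)\dd\beta+\dd w$, where $\beta$ is a fractional Brownian motion (fBm) of parameter $H>1/2$, $b$ may be a distribution and $w$ is a continuous path. Galeati and Harang proved path-by-path wellposedness when the averaged field $T^wb$ has two space derivatives with time regularity above $3/2-H$. We show that only one derivative is needed at this time regularity, together with a weaker bound on a higher derivative. When $w$ is an independent fBm of parameter $\delta\le H$, we obtain path-by-path wellposedness and a flow of diffeomorphisms for every $b\in C^\alpha$ with $\alpha>1-(H-1/2)/\delta$, one full derivative below their condition. This threshold is optimal: in dimension $d\geq3$ we construct a time-independent $b$, with every regularity below the threshold, for which pathwise uniqueness fails. The case $\delta=H$ confirms a conjecture of Matsuda and Mayorcas.
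\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the stochastic differential equation
\begin{equation}\label{eq:SDE}
\dd x_t=b(x_t)\dd\beta_t+\dd w_t,\qquad x_0\in\RR^d,\quad t\in[0,T].
\end{equation}
Here $\beta$ is an $m$-dimensional fBm of Hurst parameter $H\in(1/2,1)$, the coefficient $b$ is an $\RR^{d\times m}$-valued function or distribution, and $w$ is a continuous path. We ask how irregular $b$ can be if the perturbation $w$ is to make \eqref{eq:SDE} well posed.

We begin with what is known for $w\equiv0$. Young's theory gives uniqueness for $b\in C^\alpha_x$ with $\alpha>1/H$, and for general H\"older drivers this exponent cannot be lowered \cite{Lyons,Davie}. For fBm and uniformly elliptic $b$, Matsuda and Mayorcas \cite{MM}, improving on \cite{MP}, proved uniqueness among adapted solutions when $\alpha>1/(2H)$. They left path-by-path uniqueness and the existence of a flow open, and conjectured that uniqueness can fail below $1/(2H)$.

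If $\dd\beta_t$ is replaced by $\dd t$ and $w$ is an fBm of parameter $\delta$, Catellier and Gubinelli \cite{CG} proved uniqueness for $\alpha>1-1/(2\delta)$; see also \cite{GGu,GGe}. Hess-Childs and Rowan \cite{HR} recently showed that this condition is sharp for time-dependent drifts, by proving nonuniqueness for $\delta\geq1/2$ and instability for $\delta<1/2$. Singular drifts with regular multiplicative noise are treated in \cite{DG}, and weak existence for the It\^o analogue of \eqref{eq:SDE} in \cite{BH}.

Equation \eqref{eq:SDE} with distributional $b$ was studied by Galeati and Harang \cite{GH}. They work with the averaged fields
\[
T^wb(t,y)=\int_0^tb(y+w_r)\dd r,\qquad \Gamma^wb(t,y)=\int_0^tb(y+w_r)\dd\beta_r,
\]
and read \eqref{eq:SDE} as the nonlinear Young differential equation (YDE) $\dd\theta_t=\Gamma^wb(\dd t,\theta_t)$ for $\theta=x-w$. Their main theorem gives path-by-path wellposedness and a $C^1$ flow if
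\begin{equation}\label{eq:GH}
T^wb\in C^\gamma_tC^2_x\quad\text{for some }\gamma>\tfrac32-H.
\end{equation}
For $w$ an fBm of parameter $\delta$, they deduce wellposedness for compactly supported $b\in C^\alpha_x$ with $\alpha>2-(H-\frac12)/\delta$. When \eqref{eq:SDE} is also meaningful as a classical Young equation, they can replace the constant $2$ by $1+1/(2H)$.

In \cite{GH} probability is used only to construct $\Gamma^wb$. The linearised equation is driven by $\int\nabla\Gamma^wb(\dd r,\theta_r)$, and the second derivative in \eqref{eq:GH} serves to define this integral along \emph{every} sufficiently H\"older path $\theta$. We estimate it only along the adapted solutions of regularised equations, by stochastic sewing. This yields a $C^1$ flow, and the flow in turn excludes all other solutions, adapted or not. A counterexample then shows that, for fractional perturbations, the resulting exponent cannot be lowered.

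Several tools are borrowed. Our sewing estimate is a version of L\^e's stochastic sewing lemma \cite{Le}, in the shifted form of \cite{Ger,MP}, with conditional norms as in \cite{FHL,GGe}. The splitting of $\beta$ into a predictable part and an innovation is used as in \cite{HL}, and the first-order expansion of the solution inside the germ as in \cite{MP,MM}. Deducing path-by-path uniqueness from a regular flow is the method of \cite{Sha}. The counterexample uses a cascade of alternating shears, as does \cite{HR}. In contrast to \cite{HR}, our coefficient does not depend on time: a third coordinate of $w$ switches the shears on and off, in an order that we do not control.

\subsection{Main results}

Solutions and path-by-path wellposedness are defined in Section~\ref{sec:solution}; in the wellposedness statements they agree with the notions of \cite{GH}. Our first result weakens the analytic condition \eqref{eq:GH}.

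\begin{thm}\label{thm:analytic}
Let $H\in(1/2,1)$, let $b$ be a distribution and $w$ a deterministic continuous path. Suppose that
\begin{equation}\label{eq:spaces}
T^wb\in C^{\gamma_0}_tC^0_x\cap C^{\gamma_1}_tC^1_x\cap C^{\gamma_2}_tC^{1+\eta}_x
\end{equation}
for some $\gamma_0,\gamma_1,\gamma_2,\eta\in(0,1]$ such that
\begin{equation}\label{eq:exponents}
\gamma_1>\tfrac32-H,\qquad(\gamma_2+H-1)+\eta\,(\gamma_0+H-1)>1.
\end{equation}
Then \eqref{eq:SDE} is path-by-path well posed. The solutions are adapted to the filtration of $\beta$ and, almost surely, $x_0\mapsto x_t$ is a $C^1$-diffeomorphism of $\RR^d$ for every $t$.
\end{thm}

Condition \eqref{eq:GH} is the special case $\gamma_0=\gamma_1=\gamma_2$, $\eta=1$. The gain is that $\gamma_2$ may be smaller than $3/2-H$. In that range space regularity does not pass from $T^wb$ to $\Gamma^wb$ (Remark~\ref{rem:range}), so the deterministic uniqueness theory for YDEs is not available.

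The practical criterion in \cite{GH} is $\alpha+\nu(2H-1)>2$, where $\nu$ is the number of derivatives gained by averaging. For strongly regularising paths we can replace $2$ by $1$.

\begin{thm}\label{thm:nu}
Let $b\in C^\alpha_x$, $\alpha\in\RR$, and let $w$ be a continuous path with $T^wb\in C^{1/2}_tC^{\alpha+\nu}_x$, where $\nu\geq\max\{\frac1{2H-1},\frac1{2-2H}\}$. If
\begin{equation}\label{eq:nu}
\alpha+\nu(2H-1)>1,
\end{equation}
then Theorem~\ref{thm:analytic} applies.
\end{thm}

For $w$ an fBm of parameter $\delta$ and compactly supported $b\in C^\alpha_x$, almost surely $T^wb\in C^{1/2}_tC^{\alpha+\nu}_x$ for all $\nu<1/(2\delta)$; see \cite{GGu} and \cite[Section 1.1]{GH}. So \eqref{eq:nu} leads to the exponent
\begin{equation}\label{eq:alphac}
\alpha_c:=1-\frac1\delta\Big(H-\frac12\Big),
\end{equation}
at least for small $\delta$. Using the randomness of $w$ directly, we reach it whenever $w$ is at least as rough as $\beta$, with no assumption on the support of $b$.

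\begin{thm}\label{thm:fbm}
Let $H\in(1/2,1)$ and let $w$ be an fBm of parameter $\delta\in(0,H]$, independent of $\beta$. If $b\in C^\alpha_x$ with $\alpha>\alpha_c$, then \eqref{eq:SDE} is path-by-path well posed. The solutions are adapted to the filtration of $(\beta,w)$ and, almost surely, $x_0\mapsto x_t$ is a $C^1$-diffeomorphism of $\RR^d$ for every $t$.
\end{thm}

By Fubini's theorem, the conclusion also holds for almost every frozen realisation of $w$. The exponent $\alpha_c$ is optimal.

\begin{thm}\label{thm:sharp}
Let $d\geq3$, $m\geq2$, $H\in(1/2,1)$, and let $w$ be an fBm of parameter $\delta\in(0,1)$, independent of $\beta$. There is a deterministic, time-independent $b\in\bigcap_{\alpha<\alpha_c}C^\alpha_x$ with the following properties.
\begin{itemize}
\item[i.] Almost surely, \eqref{eq:SDE} has two distinct solutions starting from $0$.
\item[ii.] Pathwise uniqueness fails. More precisely, on a filtered probability space on which the processes $W,W'$ generating $\beta,w$ in Section~\ref{sec:fbm} are Brownian motions for the filtration, there are two adapted solutions starting from $0$ that differ almost surely.
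\end{itemize}
\end{thm}

For $\delta=H$ we have $\alpha_c=1/(2H)$, and we obtain the statement conjectured in \cite[Section 1.1]{MM}.

\begin{cor}\label{cor:MM}
Let $H\in(1/2,1)$ and let $B$ be a $5$-dimensional fBm of parameter $H$. There is $\sigma:\RR^3\to\RR^{3\times5}$, with $\sigma\sigma^\top\geq\mathrm{Id}$ and $\sigma\in C^\alpha_x$ for all $\alpha<1/(2H)$, such that pathwise uniqueness fails for the Young equation $\dd x_t=\sigma(x_t)\dd B_t$, $x_0=0$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:sharp} with $d=3$, $m=2$, $\delta=H$, and put $\sigma=(b,\mathrm{Id})$, $B=(\beta,w)$. Choose $0<\alpha<1/(2H)$ and $H'<H$ with $(1+\alpha)H'>1$. By continuity of the Young integral under mollification of $b$, the field $\Gamma^wb$ is a Young integral, and
\[
\sup_y|\Gamma^w_{s,t}b(y)-b(y+w_s)\beta_{s,t}|\lesssim|t-s|^{(1+\alpha)H'}.
\]
By Definition~\ref{def:sol}, every solution of \eqref{eq:SDE} then satisfies $|x_{s,t}-\sigma(x_s)B_{s,t}|\lesssim|t-s|^q$ for some $q>1$. Hence it is H\"older of every order below $H$ and solves the Young equation.
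\end{proof}

\begin{rem}
The constant $1$ in \eqref{eq:nu} is optimal as well. Given $\nu\geq1/2$ and $\alpha+\nu(2H-1)<1$, choose $\delta$ with $\nu<1/(2\delta)$ and $\alpha<\alpha_c$. The coefficient of Theorem~\ref{thm:sharp} is compactly supported in one variable and periodic in the others. The result quoted before \eqref{eq:alphac} therefore gives $T^wb\in C^{1/2}_tC^{\alpha+\nu}_x$ for almost every $w$, while uniqueness fails.
\end{rem}

\subsection{Outline of the paper}
Section~\ref{sec:prelim} collects the facts we need on fBm and nonlinear YDEs. Section~\ref{sec:avg} estimates multiplicative averaged fields along adapted paths. Theorems~\ref{thm:analytic}--\ref{thm:fbm} are proved in Section~\ref{sec:reg}, and Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}. Section~\ref{sec:concl} lists the cases that we do not settle.

\subsection{Notation}
\begin{itemize}
\item Increments are written $f_{s,t}=f_t-f_s$, or $f_I$ if $I=[s,t]$.
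\item $\Delta_j$, $j\geq-1$, are the Littlewood--Paley blocks. For all $\alpha\in\RR$, $C^\alpha_x=B^\alpha_{\infty,\infty}(\RR^d)$, with norm $\|g\|_\alpha=\sup_j2^{j\alpha}\|\Delta_jg\|_\infty$.
\item $\sem{\cdot}_\eta$ is the $\eta$-H\"older seminorm (Lipschitz if $\eta=1$), and $\sem{\cdot}_{\eta;D}$ is its restriction to a set $D$. For $\eta,\lambda\in(0,1)$, the weighted space $C^{\eta,\lambda}_x$ has norm $|g(0)|+\sup_{r\geq1}r^{-\lambda}\sem{g}_{\eta;\{|x|<r\}}$.
\item $C^\gamma_tE$ is the space of $\gamma$-H\"older maps $[0,T]\to E$. The norms of $C^\gamma_tC^\eta_x$ and $C^\gamma_tC^{\eta,\lambda}_x$ are $\|\cdot\|_{\gamma,\eta}$ and $\|\cdot\|_{\gamma,\eta,\lambda}$.
\item $\EE_s=\EE[\,\cdot\,|\cF_s]$ and $\|X\|_{p|s}=\|(\EE_s|X|^p)^{1/p}\|_{L^\infty(\Omega)}$, where always $p\in[2,\infty)$. Note that $\|X\|_{L^p}\le\|X\|_{p|s}\le\|X\|_{p|u}$ for $s\le u$.
\end{itemize}

\section{Preliminaries on fractional Brownian motion and nonlinear Young integration}\label{sec:prelim}

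\subsection{Properties of fractional Brownian motion}\label{sec:fbm}
Let $W,W'$ be independent two-sided Brownian motions in $\RR^m$ and $\RR^d$. Let $\cF_t$ be the completed $\sigma$-field generated by their increments up to time $t$. As our statements depend only on the law of $(\beta,w)$, we may take
\begin{equation}\label{eq:MvN}
\beta_t=c_H\int_{-\infty}^t\big((t-v)^{H-1/2}-(-v)_+^{H-1/2}\big)\dd W_v.
\end{equation}
We treat two cases side by side:
\begin{itemize}
\item[(D)] $w$ is deterministic;
\item[(R)] $w$ is the fBm given by \eqref{eq:MvN} with $(\delta,W')$ in place of $(H,W)$.
\end{itemize}
For $0\le u<r$ we have $\beta_r=\EE_u\beta_r+\tilde\beta^u_r$, where $\tilde\beta^u_r=c_H\int_u^r(r-v)^{H-1/2}\dd W_v$ is independent of $\cF_u$. The predictable part is smooth for $r>u$, with derivative
\[
\mu^u_r:=\partial_r\EE_u\beta_r=c_H\big(H-\tfrac12\big)\big(\tfrac32-H\big)\int_{-\infty}^u(r-v)^{H-5/2}W_{v,u}\dd v.
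\]

Throughout, $\eps>0$ is small in terms of the exponents involved, and $H':=H-\eps>1/2$. Set
\[
\Lambda_t=1+\sup_{0\le u\le t,\ v<u}\frac{|W_{v,u}|+|W'_{v,u}|}{(u-v)^{1/2-\eps}+(u-v)^{1/2+\eps}}.
\]
This process is adapted, nondecreasing, and has moments of all orders. Since $\Lambda_T-\Lambda_s$ is bounded by H\"older seminorms of $W,W'$ on $[s,T]$, we have $\EE_s\Lambda_T^p\lesssim\Lambda_s^p$. The formula for $\mu$ gives
\begin{equation}\label{eq:mu}
|\mu^u_r|+(r-u)|\partial_r\mu^u_r|\lesssim\Lambda_u(r-u)^{H'-1},\qquad \EE_u|\beta_{u,r}|^2\lesssim\Lambda_u^2(r-u)^{2H'}.
\end{equation}
In case (R), integration by parts in \eqref{eq:MvN} likewise gives
\begin{equation}\label{eq:wHolder}
|w_{s,t}|\lesssim\Lambda_t|t-s|^{\delta-\eps}.
\end{equation}

A \emph{cutoff} is an adapted nonincreasing process $\chi$ with values in $\{0,1\}$. Unless stated otherwise, $\chi_t=\mathbf 1_{\{\Lambda_t\le R\}}$ for an arbitrary $R\geq1$, and constants may depend on $p$ and $R$. For this choice,
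\begin{equation}\label{eq:chi}
\|\chi_s\Lambda_T^2\|_{p|s}\lesssim1,\qquad \PP(\chi_T=1)\to1\quad\text{as }R\to\infty.
\end{equation}

\subsection{Nonlinear Young integration and equations}

\begin{defn}\label{def:sol}
Let $A:[0,T]\times\RR^d\to\RR^d$ be continuous. A continuous path $\theta$, defined on a subinterval of $[0,T]$, \emph{solves} $\dd\theta_t=A(\dd t,\theta_t)$ if there are $C>0$ and $q>1$ such that $|\theta_{s,t}-A_{s,t}(\theta_s)|\le C|t-s|^q$ for all $s<t$.
\end{defn}

We use the following standard results \cite{CG,HuLe,Gal}; see also \cite[Section 2.2]{GH}. They involve parameters $\gamma,\eta,\lambda\in(0,1)$ with
\begin{equation}\label{eq:H}
\gamma>1/2,\qquad\gamma(1+\eta)>1,\qquad\eta+\lambda\le1.\tag{H}
\end{equation}

\begin{thm}\label{thm:young}
\leavevmode
\begin{itemize}
\item[i.] Let $A\in C^\gamma_tC^\eta_{x,loc}$ and $\theta\in C^\rho_t$ with $\gamma+\eta\rho>1$. The sums $\sum_iA_{t_i,t_{i+1}}(\theta_{t_i})$ converge to an integral, linear and continuous in $A$, such that
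\[
\Big|\int_s^tA(\dd r,\theta_r)-A_{s,t}(\theta_s)\Big|\lesssim\|A\|_{\gamma,\eta}\sem{\theta}_\rho^\eta\,|t-s|^{\gamma+\eta\rho}.
\]
Here the norm of $A$ need only be taken over the range of $\theta$.
\item[ii.] Let $A\in C^\gamma_tC^{\eta,\lambda}_x$ with \eqref{eq:H}. From every $\theta_0$ the YDE has a solution, whose $C^\gamma_t$-norm is at most $C\exp(C\|A\|_{\gamma,\eta,\lambda}^2)(1+|\theta_0|)$.
\item[iii.] Suppose that in addition all space derivatives of $A$ belong to $C^\gamma_tC^{\eta,\lambda}_x$. Then the solution $\Phi_t(x)$ from $x$ is unique, smooth in $x$, and depends measurably on $A|_{[0,t]}$. For $\tilde A$ with the same regularity as $A$,
\[
\nabla_x\int_0^t\tilde A(\dd r,\Phi_r(x))=\int_0^t\dd V_r\,\nabla\Phi_r(x),\qquad V_t=\int_0^t\nabla\tilde A(\dd r,\Phi_r(x)).
\]
\end{itemize}
\end{thm}

By part i., for $A$ as in part ii., Definition~\ref{def:sol} is equivalent to requiring $\theta\in C^\gamma_t$ and $\theta_{s,t}=\int_s^tA(\dd r,\theta_r)$.

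We also use a weighted Kolmogorov criterion. It follows by applying the usual one on unit cubes and summing; compare \cite[Section 3]{GH}.

\begin{lem}\label{lem:kolm}
Let $0<\gamma<h\le1$, $0<\eta<\eta'\le1$, $\lambda\in(0,1)$, and let $p$ be large enough. If $A(0,\cdot)=0$ and
\[
\|A_{s,t}(x)\|_{L^p}\le K|t-s|^h,\qquad\|A_{s,t}(x)-A_{s,t}(y)\|_{L^p}\le K|t-s|^h|x-y|^{\eta'},
\]
then a modification of $A$ satisfies $\EE\|A\|_{\gamma,\eta,\lambda}^p\lesssim K^p$.
\end{lem}

\subsection{Concepts of existence and uniqueness}\label{sec:solution}
We call a matrix-valued coefficient $f(t,x)$ with $m$ columns \emph{regular} if
\begin{itemize}
\item in case (D), $f$ is deterministic, and $f$ and all its space derivatives are bounded and continuous;
\item in case (R), $f(t,x)=g(x+w_t)$ with a deterministic $g\in C^\infty_b$.
\end{itemize}
For regular $f$ let $\Gamma f(t,x)=\int_0^tf(r,x)\dd\beta_r$, which is a Wiener integral given $w$. Its increments have conditional variance $\lesssim\|f\|_\infty^2|t-s|^{2H}$. By Lemma~\ref{lem:kolm}, $\nabla^k\Gamma f=\Gamma\nabla^kf$ belongs to $C^{H'}_tC^{\eta,\lambda}_x$ for all $k$ and all $\eta,\lambda\in(0,1)$. For the same reason, $\sum_j\Gamma\Delta_jf$ converges to $\Gamma f$ in these spaces, in probability.

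As in \cite{GH}, $\Gamma^wb(t,x)$ is the limit in probability of $\int_0^tb^n(x+w_r)\dd\beta_r$, where $b^n$ are mollifications of $b$. Corollary~\ref{cor:Gamma} shows that it exists and has a continuous version in all the situations we consider.

\begin{defn}
A path $x$ is a \emph{solution} of \eqref{eq:SDE} for a given $\omega$ if $\theta=x-w$ solves $\dd\theta_t=\Gamma^wb(\omega)(\dd t,\theta_t)$. The equation is \emph{path-by-path well posed} if there is an event of probability one on which, for every $x_0\in\RR^d$, exactly one solution on $[0,T]$ starts from $x_0$.
\end{defn}

\section{Averaged fields along adapted paths}\label{sec:avg}

We estimate $\int\Gamma f(\dd r,\theta_r)$ by predicting its increments from an earlier time $u$, as if $\theta$ moved like $y+c\beta_{u,\cdot}$ after $u$. For an interval $I\subset[u,T]$ and $\cF_u$-measurable $y\in\RR^d$, $c\in\RR^{d\times m}$, define
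\begin{equation}\label{eq:Pi}
\Pi^u_If(y,c)=\int_I\EE_u\big[f(r,y+c\beta_{u,r})\,\xi^u_r\big]\dd r,\qquad\xi^u_r:=\mu^u_r+\frac{H}{r-u}\,\tilde\beta^u_r.
\end{equation}
The integral converges absolutely, because \eqref{eq:mu} gives
\begin{equation}\label{eq:xi}
\EE_u|\xi^u_r|^2\lesssim\Lambda_u^2(r-u)^{2H'-2}.
\end{equation}
When $c=0$, independence allows us to replace $\xi^u_r$ by $\mu^u_r$. The aim of this section is the following estimate.

\begin{thm}\label{thm:sewing}
Let $f$ be regular, $\theta$ an adapted process with paths in $C^{H'}_t$, $c$ a bounded adapted $\RR^{d\times m}$-valued process, and $\chi$ any cutoff. Let $[S,U]\subset[0,T]$, $h>1/2$ and $q>1$. Suppose that, whenever $S\le s\le u\le s+2\tau$ and $I=[u+\tau,u+2\tau]\subset[S,U]$, the variable $\hat\Pi=\Pi^u_If(\theta_s+c_s\beta_{s,u},c_s)$ satisfies
\[
\|\chi_s\hat\Pi\|_{p|S}\le K_1\tau^h,\qquad\big\|\chi_u\big(\Pi^u_If(\theta_u,c_u)-\hat\Pi\big)\big\|_{p|S}\le K_2\tau^q.
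\]
Then, with $C=C(p,h,q)$,
\[
\Big\|\chi_U\int_S^U\Gamma f(\dd r,\theta_r)\Big\|_{p|S}\le CK_1|U-S|^h+CK_2|U-S|^q.
\]
The same holds if $f$ is the sum of a regular coefficient and a bounded $\cF_S$-measurable matrix.
\end{thm}

\subsection{Properties of the predictions}

\begin{lem}\label{lem:tower}
If $s\le u$, $I\subset[u,T]$ and $y,c$ are $\cF_s$-measurable, then
\[
\EE_s\Pi^u_If(y+c\beta_{s,u},c)=\Pi^s_If(y,c).
\]
\end{lem}

\begin{proof}
Fix $r>u$. Each component of $\tilde\beta^u_r$ has variance $c_H^2(r-u)^{2H}/(2H)$. As $\ell\downarrow0$, its covariance with the same component of $\ell^{-1}(\tilde\beta^u_{r+\ell}-\tilde\beta^u_r)$ tends to
\[
c_H^2\big(H-\tfrac12\big)\int_u^r(r-v)^{2H-2}\dd v=\tfrac12c_H^2(r-u)^{2H-1}.
\]
Put $\mathcal G_u=\cF_u\vee\sigma(\beta_r,W')$. Gaussian regression gives $\ell^{-1}\EE[\beta_{r,r+\ell}|\mathcal G_u]\to\xi^u_r$ in $L^2$. The same holds with $s$ in place of $u$, and $\mathcal G_s\subset\mathcal G_u$, so $\EE[\xi^u_r|\mathcal G_s]=\xi^s_r$. The variable $Y=f(r,y+c\beta_{s,r})$ is bounded and $\mathcal G_s$-measurable, hence $\EE_s[Y\xi^u_r]=\EE_s[Y\xi^s_r]$. Integrate over $r\in I$.
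\end{proof}

\begin{lem}\label{lem:bounds}
Let $f$ be regular and $I=[u+\tau,u+2\tau]\subset[0,T]$.
\begin{itemize}
\item[i.] In case (D), let $F=\int_0^\cdot f(r,\cdot)\dd r$ and $\gamma,\eta\in(0,1]$. If $\|F_{s,t}\|_\infty\le L|t-s|^\gamma$ for all $s,t$, then
\[
|\Pi^u_If(y,0)|\lesssim L\Lambda_u\tau^{\gamma+H'-1}.
\]
If $\sem{F_{s,t}}_\eta\le L|t-s|^\gamma$ for all $s,t$, then
\[
|\Pi^u_If(y,0)-\Pi^u_If(y',0)|\lesssim L\Lambda_u\tau^{\gamma+H'-1}|y-y'|^\eta.
\]
\item[ii.] In case (R), let $f=g(\cdot+w)$. Then $|\Pi^u_If(y,c)|\lesssim\|g\|_\infty\Lambda_u\tau^{H'}$, and
\begin{align*}
|\Pi^u_If(y,c)|&\lesssim\|g\|_a\Lambda_u\tau^{H'+\delta a}&&\text{if }a<0,\\
|\Pi^u_If(y,c)-\Pi^u_If(y',c')|&\lesssim\|g\|_a\Lambda_u^2\tau^{H'+\delta(a-1)}\big(|y-y'|+\tau^{H'}|c-c'|\big)&&\text{if }a<1.
\end{align*}
\end{itemize}
\end{lem}

\begin{proof}
For i., write $I=[v,t]$ and integrate by parts:
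\[
\Pi^u_If(y,0)=F_{v,t}(y)\mu^u_t-\int_v^tF_{v,r}(y)\,\partial_r\mu^u_r\dd r.
\]
Both bounds now follow from \eqref{eq:mu}.

For ii., the variable $w_r-\EE_uw_r$ is centred Gaussian, with covariance a fixed multiple of $(r-u)^{2\delta}\mathrm{Id}$, and is independent of $\cF_u\vee\sigma(W)$. Integrating it out in \eqref{eq:Pi} replaces $g(\cdot+w_r)$ by $g_r(\cdot+\EE_uw_r)$, where $g_r$ is a Gaussian convolution of $g$. For $r\in I$, the standard heat kernel bounds give $\|g_r\|_\infty\le\|g\|_\infty$ and $\|\nabla^kg_r\|_\infty\lesssim\tau^{\delta(a-k)}\|g\|_a$ when $a<k$. Conclude by the Cauchy--Schwarz inequality, \eqref{eq:mu} and \eqref{eq:xi}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sewing}}
For $n\geq0$ put $\tau_n=2^{-n}(U-S)$, $t_i=S+i\tau_n$, $I_i=[t_i,t_{i+1}]$, $u_i=t_{i-1}\vee S$, and
\[
X_n=\sum_{i=0}^{2^n-1}\Pi^{u_i}_{I_i}f(\theta_{u_i},c_{u_i}).
\]

\emph{Step 1: $X_n\to\int_S^U\Gamma f(\dd r,\theta_r)$ in probability.} In this step constants may depend on $f$ and $c$. By \eqref{eq:mu} and \eqref{eq:xi}, replacing $c$ by $0$ changes each summand by $O(\Lambda_T^2\tau_n^{2H'})$. As $2H'>1$, we may assume $c=0$.

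Given $\cF_{u_i}\vee\sigma(W')$, the variable $\Gamma_{I_i}f(\theta_{u_i})$ is Gaussian, with mean $\int_{I_i}f(r,\theta_{u_i})\mu^{u_i}_r\dd r$ and variance $O(\tau_n^{2H})$. Hence the differences $\Gamma_{I_i}f(\theta_{u_i})-\Pi^{u_i}_{I_i}f(\theta_{u_i},0)$ have $L^2$-norm $O(\tau_n^{H'})$ and mean zero given $\cF_{u_i}$. They are $\cF_{t_{i+1}}$-measurable, so they are orthogonal when their indices differ by at least $2$. Their sum is therefore $O(\tau_n^{H'-1/2})$ in $L^2$. Finally, $\Gamma_{I_i}f(\theta_{u_i})-\Gamma_{I_i}f(\theta_{t_i})=O(\tau_n^{2H'})$ almost surely, uniformly in $i$, and Theorem~\ref{thm:young}.i applies.

\emph{Step 2: Uniform bounds.} Decompose $(S,U]$ into the intervals $(S+\tau_n,S+2\tau_n]$, $n\geq1$. The first hypothesis with $s=u=S$ gives $\|\chi_SX_0\|_{p|S}\lesssim K_1|U-S|^h$.

Let $n\geq1$. For $i\geq2$ put $s_i=t_{2\lfloor i/2\rfloor-2}\in\{t_{i-3},t_{i-2}\}$. This is the time from which $I_i$ is predicted in $X_{n-1}$. Let $\hat\Pi_i$ be the variable $\hat\Pi$ associated with $(s_i,u_i,I_i)$. The intervals $I_0,I_1$ are predicted from $S$ in both $X_n$ and $X_{n-1}$. So additivity in $I$ and Lemma~\ref{lem:tower} give
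\[
X_n-X_{n-1}=\sum_{i\geq2}\big(\Pi^{u_i}_{I_i}f(\theta_{u_i},c_{u_i})-\hat\Pi_i\big)+\sum_{i\geq2}D_i,\qquad D_i:=\hat\Pi_i-\EE_{s_i}\hat\Pi_i.
\]
On $\{\chi_U=1\}$ we may insert the factors $\chi_{u_i}$ in the first sum and $\chi_{s_i}$ in the second. Now $D_i$ is $\cF_{t_{i-1}}$-measurable and $t_{i-1}\le s_{i+2}$. Thus the variables $\chi_{s_i}D_i$ with $i$ of fixed parity are martingale differences. The conditional Burkholder and Minkowski inequalities yield
\[
\|\chi_U(X_n-X_{n-1})\|_{p|S}\lesssim2^nK_2\tau_n^q+2^{n/2}K_1\tau_n^h.
\]
Sum over $n$, and conclude by Step 1 and Fatou's lemma. All conditioning above is on $\sigma$-fields containing $\cF_S$, so the last assertion has the same proof.\qed

\subsection{Construction of the multiplicative averaged field}

Part i.\ of the next corollary recovers the construction of \cite{GH}, which rests on an inequality of Hairer and Li \cite{HL}.

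\begin{cor}\label{cor:Gamma}
Let $\gamma\in(1/2,H)$, $\eta,\lambda\in(0,1)$, and let $f^n$ be regular. Assume one of the following.
\begin{itemize}
\item[i.] In case (D), $\int_0^\cdot f^n\dd r\to T^wb$ in $C^{\gamma'}_tC^{\eta'}_x$, where $\gamma<\gamma'+H-1$ and $\eta<\eta'<1$.
\item[ii.] In case (R), $f^n=g^n(\cdot+w)$ and $g^n\to b$ in $C^\alpha_x$, where $\eta<\alpha+(H-\gamma)/\delta$.
\end{itemize}
Then $\Gamma^wb$ exists, and $\Gamma f^n\to\Gamma^wb$ in $C^\gamma_tC^{\eta,\lambda}_x$, in probability.
\end{cor}

\begin{proof}
In case i., choose $\eps$ so that $h:=\gamma'+H'-1>\gamma$. In case ii., choose $\eps$, $a<0$ and $\eta'\in(\eta,1)$ so that $h:=H'+\delta a>\gamma$ and $a+\eta'<\alpha$. Apply Theorem~\ref{thm:sewing} with $\theta\equiv x$ and $c=0$, so that $K_2=0$. By Lemma~\ref{lem:bounds} and \eqref{eq:chi}, for regular $f$,
\begin{equation}\label{eq:HL}
\|\chi_T\Gamma_{s,t}f(x)\|_{L^p}\lesssim\|F\|_{C^{\gamma'}_tL^\infty_x}|t-s|^h,\quad\text{respectively}\quad\lesssim\|g\|_a|t-s|^h.
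\end{equation}
Use this also for $f(\cdot,\cdot+z)-f$, recalling that $\|g(\cdot+z)-g\|_a\lesssim|z|^{\eta'}\|g\|_{a+\eta'}$. Lemma~\ref{lem:kolm} then bounds the $L^p$-norm of $\chi_T\|\Gamma f\|_{\gamma,\eta,\lambda}$ by a multiple of $\|F\|_{\gamma',\eta'}$, respectively $\|g\|_{a+\eta'}$. Thus $\Gamma f^n$ is Cauchy in probability.

To identify the limit, let $b^n$ be mollifications of $b$. In case ii., apply \eqref{eq:HL} to $b^n-g^n$. In case i., fix $x$, decrease $\gamma'$ slightly, and apply \eqref{eq:HL} to the space-independent coefficient $r\mapsto b^n(x+w_r)-f^n(r,x)$, whose primitive tends to $0$ in $C^{\gamma'}_t$.
\end{proof}

\begin{rem}\label{rem:range}
No bound like the first one in \eqref{eq:HL} holds for $\gamma'<3/2-H$. The primitive of $\cos(Nt)$ has $C^{\gamma'}_t$-norm of order $N^{\gamma'-1}$, while $\int_0^T\cos(Nt)\dd\beta_t$ has standard deviation of order $N^{1/2-H}$. The arXiv version of \cite{GH} states the bound for all $\gamma'>1-H$, but its main results use it only for $\gamma'>3/2-H$.
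\end{rem}

\section{Wellposedness of the perturbed equation}\label{sec:reg}

\subsection{A priori estimates}

\begin{lem}\label{lem:apriori}
Let $f$ be regular and $\RR^{d\times m}$-valued, $\rho\in(1/2,H']$ and $h>1/2$. Suppose that for all $I=[u+\tau,u+2\tau]$ and all $y,y'$,
\[
|\Pi^u_If(y,0)|\le L\Lambda_u^2\tau^\rho,\qquad|\Pi^u_If(y,0)-\Pi^u_If(y',0)|\le L\Lambda_u^2\tau^h|y-y'|.
\]
Then the solution of $\dd\theta_t=\Gamma f(\dd t,\theta_t)$ from any $x\in\RR^d$ satisfies $\|\chi_t\theta_{s,t}\|_{p|s}\le C|t-s|^\rho$. The constant $C$ is independent of $x$ and depends on $f$ only through $L$.
\end{lem}

\begin{proof}
Use the cutoff $\chi'_t=\chi_t\mathbf 1\{\sem{\theta}_{\rho;[0,t]}\le k\}$. The quantity
\[
N_\ell=\sup_{0<t-s\le\ell}|t-s|^{-\rho}\|\chi'_t\theta_{s,t}\|_{p|s}
\]
is finite. On intervals of length at most $\ell$, Theorem~\ref{thm:sewing} applies with $c=0$, exponents $\rho$ and $h+\rho$, and constants $K_1\lesssim L$, $K_2\lesssim LN_\ell$. Hence $N_\ell\le C(1+\ell^hN_\ell)$, with $C$ independent of $k$. Choose $\ell$ with $C\ell^h\le1/2$, split longer intervals into pieces of length at most $\ell$, and let $k\to\infty$.
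\end{proof}

For the linearised equation, fix $h>1/2$ and write
\[
[Y]_p=\sup_{s<t}|t-s|^{-h}\|\chi_tY_{s,t}\|_{L^p}.
\]

\begin{lem}\label{lem:linear}
Let $V,Y,G$ be adapted matrix-valued processes with paths in $C^h_t$.
\begin{itemize}
\item[i.] We have $[\int_0^\cdot\dd V\,Y]_p\lesssim[V]_{2p}\,(\|Y_0\|_{L^{2p}}+[Y]_{2p})$.
\item[ii.] If $\dd Y=\dd V\,Y+\dd G$ and $\|\chi_tV_{s,t}\|_{p|s}\le K|t-s|^h$ for all $s<t$, then $[Y]_p\le C(K,h,T)\,(\|Y_0\|_{L^p}+[G]_p)$.
\end{itemize}
\end{lem}

\begin{proof}
Dyadic refinement of Riemann sums gives
\[
\int_s^t\dd V\,Y=V_{s,t}Y_s+\sum_{[u,v]}V_{r,v}Y_{u,r},\qquad r=\frac{u+v}2,
\]
where $[u,v]$ runs over the dyadic subintervals of $[s,t]$. Since $\chi_t\le\chi_v\chi_r$ and $2h>1$, part i.\ follows from H\"older's inequality.

For ii., replace $\chi_t$ by $\chi_t\mathbf 1\{\sem{Y}_{h;[0,t]}\le k\}$, which makes $[Y]_p$ finite and preserves the hypothesis. Conditioning on $\cF_r$ gives
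\[
\|\chi_vV_{r,v}\,\chi_rY_{u,r}\|_{L^p}\le K|v-r|^h\|\chi_rY_{u,r}\|_{L^p},
\]
and similarly for the term $V_{s,t}Y_s$. So the restriction $N$ of $[Y]_p$ to an interval $[S,S+\ell]$ satisfies
\[
N\le K\|\chi_SY_S\|_{L^p}+CK\ell^hN+[G]_p.
\]
Choose $\ell$ with $CK\ell^h\le1/2$, iterate over consecutive intervals, and let $k\to\infty$.
\end{proof}

\subsection{A criterion for path-by-path wellposedness}

\begin{prop}\label{prop:criterion}
Let $f^n$ be regular and $\RR^{d\times m}$-valued, and let $\Phi^n$ be the flow of $\Gamma f^n$. Assume the following.
\begin{itemize}
\item[(a)] $\Gamma f^n\to A$ in probability in $C^\gamma_tC^{\eta,\lambda}_x$, for some parameters satisfying \eqref{eq:H}.
\item[(b)] There are $h\in(1/2,H']$ and $\kappa\in(0,1)$ such that, for all $p,R$ and $k\in\{1,2\}$, uniformly in $n,j,x$ and $s<t$,
\[
\Big\|\chi_t\int_s^t\Gamma(\Delta_j\nabla^kf^n)(\dd r,\Phi^n_r(x))\Big\|_{p|s}\lesssim2^{j(k-1-\kappa)}|t-s|^h.
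\]
\end{itemize}
Then, almost surely, $\dd\theta_t=A(\dd t,\theta_t)$ has a unique solution $\Phi_\cdot(x)$ from every $x$, and every $\Phi_t$ is a $C^1$-diffeomorphism of $\RR^d$. Along a deterministic subsequence, almost surely $\Phi^n_t(x)\to\Phi_t(x)$ for all $t,x$.
\end{prop}

\begin{proof}
\emph{Step 1: Moments of the Jacobian.} We omit $n$; all bounds are uniform in $n$. Set
\[
J^x=\nabla\Phi(x),\qquad V^x=\int_0^\cdot\Gamma(\nabla f)(\dd r,\Phi_r(x)),\qquad V^{x,j,k}=\int_0^\cdot\Gamma(\Delta_j\nabla^kf)(\dd r,\Phi_r(x)).
\]
By Theorem~\ref{thm:young}.iii, $\dd J^x=\dd V^xJ^x$, and so $\det J^x_t=\exp(\operatorname{tr}V^x_t)$. Summing (b) over $j$ gives $\|\chi_tV^x_{s,t}\|_{p|s}\lesssim|t-s|^h$. By Lemma~\ref{lem:linear}.ii, $[J^x]_p\lesssim1$ for every $p$.

\emph{Step 2: Continuity of the Jacobian.} We have $\nabla_xV^{x,j,1}=\int_0^\cdot\dd V^{x,j,2}J^x$. By (b), Step 1 and Lemma~\ref{lem:linear}.i, $[\nabla_xV^{x,j,1}]_p\lesssim2^{j(1-\kappa)}$. Therefore
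\[
[V^x-V^y]_p\lesssim\sum_j2^{-j\kappa}\min\{1,2^j|x-y|\}\lesssim|x-y|^\kappa.
\]
The difference $Y=J^x-J^y$ solves $\dd Y=\dd V^xY+\dd(V^x-V^y)J^y$ with $Y_0=0$. The two parts of Lemma~\ref{lem:linear} give $[J^x-J^y]_p\lesssim|x-y|^\kappa$.

Fix an open ball $B$, and let $N_n$ be the sum of the H\"older norms of $J$ and $V$ on $[0,T]\times B$, of a fixed positive order below $\min\{\kappa,h\}$. Kolmogorov's criterion gives $\sup_n\EE[\chi_TN_n]<\infty$.

\emph{Step 3: A limiting flow.} Pass to a subsequence along which (a) holds almost surely. By Fatou's lemma and \eqref{eq:chi}, almost surely $\liminf_nN_n<\infty$ for every ball $B$ of integer radius centred at $0$. Fix such an $\omega$ and such a ball.

By Theorem~\ref{thm:young}.ii and the Arzel\`a--Ascoli theorem, along a further subsequence $\Phi^n$ and $\nabla\Phi^n$ converge uniformly on $[0,T]\times B$ to continuous maps $\Phi$ and $\nabla\Phi$. The formula for the determinant shows that $\nabla\Phi$ is invertible. Passing to the limit in Theorem~\ref{thm:young}.i, we get
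\begin{equation}\label{eq:remainder}
|\Phi_t(x)-\Phi_s(x)-A_{s,t}(\Phi_s(x))|\le C|t-s|^{\gamma(1+\eta)}\qquad\text{for all }x\in B.
\end{equation}
In particular, $\Phi_\cdot(x)$ is a solution.

\emph{Step 4: Uniqueness.} Let $\theta$ be any solution with $\theta_{t_0}=\Phi_{t_0}(x)$ for some $t_0$ and some $x\in B$. The inverse function theorem with a continuous parameter gives a continuous path $y$, defined near $t_0$, with $y_{t_0}=x$ and $\Phi_t(y_t)=\theta_t$. It also gives $|z-z'|\le C|\Phi_t(z)-\Phi_t(z')|$ for $t$ near $t_0$ and $z,z'$ near $x$. Since $\Phi_s(y_s)=\theta_s$, Definition~\ref{def:sol} and \eqref{eq:remainder} imply, for some $q>1$,
\[
|y_{s,t}|\lesssim|\theta_t-\Phi_t(y_s)|\le|\theta_{s,t}-A_{s,t}(\theta_s)|+|\Phi_t(y_s)-\theta_s-A_{s,t}(\theta_s)|\lesssim|t-s|^q.
\]
So $y$ is constant. The set of times at which $\theta_t=\Phi_t(x)$ is thus open and closed, and $\theta=\Phi_\cdot(x)$ on its whole interval of definition.

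This proves uniqueness. It also shows that $\Phi$ does not depend on $B$ or on the subsequence, and that $\Phi_t$ is injective. Given $z\in\RR^d$, apply Theorem~\ref{thm:young}.ii to the field $A(t-\cdot,\cdot)-A(t,\cdot)$ and reverse time. This produces a solution on $[0,t]$ ending at $z$, so $\Phi_t$ is onto, and hence a $C^1$-diffeomorphism.

Finally, along the deterministic subsequence of Step 3, $\Phi^n_\cdot(x)$ is bounded in $C^\gamma_t$ and each uniform limit point is a solution from $x$. It therefore converges to $\Phi_\cdot(x)$.
\end{proof}

\subsection{Proofs of the main wellposedness results}
For Theorems~\ref{thm:analytic} and \ref{thm:fbm} it suffices to check (a) and (b) with $A=\Gamma^wb$. Indeed, then $x_t=w_t+\Phi_t(x_0-w_0)$, and adaptedness is inherited from $\Phi^n$. Below we write $\theta=\Phi^n_\cdot(x)$, and all constants are independent of $n,j,x$.

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
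Let $F=T^wb$. Replacing $\gamma_0$ by $\max\{\gamma_0,\gamma_1\}$, we may assume $\gamma_0\geq\gamma_1$. Condition \eqref{eq:spaces} gives three bounds on $\|\Delta_jF_{s,t}\|_\infty$. Interpolate the first two with the third, giving the third a small weight. After slightly decreasing $\gamma_0,\gamma_1,\eta$, while keeping \eqref{eq:exponents} and $\gamma_0\geq\gamma_1$, we obtain $\kappa\in(0,1)$ such that
\begin{equation}\label{eq:LP}
\|\Delta_jF_{s,t}\|_\infty\lesssim2^{-j\kappa}\min\big\{|t-s|^{\gamma_0},\ 2^{-j}|t-s|^{\gamma_1},\ 2^{-j(1+\eta)}|t-s|^{\gamma_2}\big\}.
\end{equation}
Put $h_i=\gamma_i+H'-1$, with $\eps$ so small that $h_0\geq h_1>1/2$ and $h_2+\eta h_0>1$.

Extend $F$ constantly in time outside $[0,T]$, mollify it in $(t,x)$, and subtract the value at $t=0$. The resulting fields $F^n$ satisfy \eqref{eq:LP} uniformly in $n$, and $f^n=\partial_tF^n$ is regular. Moreover $F^n\to F$ in $C^{\gamma'}_tC^{\eta'}_x$ for all $\gamma'<\gamma_1$ and $\eta'<1$. So (a) follows from Corollary~\ref{cor:Gamma}.

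Summing \eqref{eq:LP} over $j$ gives $\|F^n_{s,t}\|_\infty\lesssim|t-s|^{\gamma_0}$ and $\|\nabla F^n_{s,t}\|_\infty\lesssim|t-s|^{\gamma_1}$. By Lemmas~\ref{lem:bounds}.i and \ref{lem:apriori},
\begin{equation}\label{eq:thetaD}
\|\chi_t\theta_{s,t}\|_{p|s}\lesssim|t-s|^{h_0}.
\end{equation}
Let $G=\Delta_j\nabla^kF^n$ and $L=2^{j(k-1-\kappa)}$. By \eqref{eq:LP} and Bernstein's inequality, $\|G_{s,t}\|_\infty\lesssim L|t-s|^{\gamma_1}$ and $\sem{G_{s,t}}_\eta\lesssim L|t-s|^{\gamma_2}$. For $f=\partial_tG$, Lemma~\ref{lem:bounds}.i gives
\[
|\Pi^u_If(\theta_s,0)|\lesssim L\Lambda_u\tau^{h_1},\qquad|\Pi^u_If(\theta_u,0)-\Pi^u_If(\theta_s,0)|\lesssim L\Lambda_u\tau^{h_2}|\theta_{s,u}|^\eta.
\]
By \eqref{eq:chi} and \eqref{eq:thetaD}, Theorem~\ref{thm:sewing} applies with $c=0$, $h=h_1$, $q=h_2+\eta h_0$ and $K_1,K_2\lesssim L$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nu}]
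As in \cite{GH}, interpolating the hypothesis with $\|T^w_{s,t}b\|_\alpha\le\|b\|_\alpha|t-s|$ gives $T^wb\in C^\gamma_tC^{\alpha+2\nu(1-\gamma)}_x$ for all $\gamma\in[1/2,1]$. For small $\zeta>0$, take $\eta=1$ and
\[
\gamma_0=\tfrac32-H+\tfrac1{2\nu},\qquad\gamma_1=\tfrac32-H+\zeta,\qquad\gamma_2=\tfrac32-H-\tfrac1{2\nu}+\zeta.
\]
These lie in $[1/2,1]$ by the lower bound on $\nu$. By \eqref{eq:nu}, the corresponding space regularities exceed $0$, $1$ and $2$. Finally, $\gamma_0+\gamma_2+2H-2=1+\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fbm}]
Decreasing $\alpha$, we may assume $\alpha_c<\alpha<1$ and $\alpha\ne0$. Choose $\eps$ so that
\[
h:=H+\delta(\alpha-1)-2\eps>1/2.
\]
Let $b^n$ be mollifications of $b$ and $f^n=b^n(\cdot+w)$. Then $\|b^n\|_\alpha\lesssim\|b\|_\alpha$, and $b^n\to b$ in $C^{\alpha'}_x$ for all $\alpha'<\alpha$. So (a) follows from Corollary~\ref{cor:Gamma}, with $\gamma$ close to $1/2$ and then $\eta$ close to $1$.

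\emph{Step 1: Expansion of the solution.} Put $c_t=0$ if $\alpha<0$, and $c_t=b^n(\theta_t+w_t)$ if $\alpha>0$. We claim that for $0\le u-s\le2\tau\le T$,
\begin{equation}\label{eq:controlled}
\|\chi_u(\theta_{s,u}-c_s\beta_{s,u})\|_{p|s}+\tau^{H'}\|\chi_uc_{s,u}\|_{p|s}\lesssim\tau^{h+\delta}.
\end{equation}
In both cases, Lemma~\ref{lem:bounds}.ii with $a=\alpha$ gives
\begin{equation}\label{eq:LipPi}
|\Pi^u_If^n(y,0)-\Pi^u_If^n(y',0)|\lesssim\Lambda_u^2\tau^{h+\eps}|y-y'|.
\end{equation}
If $\alpha<0$, Lemma~\ref{lem:apriori} applies with $\rho=H'+\alpha\delta\geq h+\delta$, and \eqref{eq:controlled} follows.

Let $\alpha>0$. Now Lemma~\ref{lem:apriori} applies with $\rho=H'$, so $\|\chi_t\theta_{s,t}\|_{p|s}\lesssim|t-s|^{H'}$. Since $\delta\le H$, this and \eqref{eq:wHolder} give $\|\chi_tc_{s,t}\|_{p|s}\lesssim|t-s|^{\alpha(\delta-\eps)}$. As $H'+\alpha(\delta-\eps)\geq h+\delta$, the second term of \eqref{eq:controlled} is bounded as claimed.

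For the first term, write
\[
\theta_{S,U}-c_S\beta_{S,U}=\int_S^U\Gamma(f^n-c_S)(\dd r,\theta_r).
\]
Apply Theorem~\ref{thm:sewing} to $f^n-c_S$, taking the matrix process in that theorem to be zero. By \eqref{eq:mu} and \eqref{eq:wHolder},
\begin{align*}
|\hat\Pi|&=\Big|\int_I\EE_u\big[b^n(\theta_s+w_r)-b^n(\theta_S+w_S)\big]\mu^u_r\dd r\Big|\\
&\lesssim\Lambda_u^2\,\tau^{H'}\big(|\theta_{S,s}|^\alpha+|U-S|^{\alpha(\delta-\eps)}\big).
\end{align*}
So the first hypothesis holds with exponent $H'$ and $K_1\lesssim|U-S|^{\alpha(\delta-\eps)}$. By \eqref{eq:LipPi}, the second holds with $K_2\lesssim1$ and $q=h+\eps+H'=h+H$. Since $q>1$ and $q\geq h+\delta$, this proves \eqref{eq:controlled}.

\emph{Step 2: Proof of (b).} Let $g=\Delta_j\nabla^kb^n$ and $a=\alpha-1-\eps<0$. Then $\|g\|_a\lesssim L:=2^{j(k-1-\eps)}$ and $H'+\delta a\geq h$. We apply Theorem~\ref{thm:sewing} to $f=g(\cdot+w)$, with the process $c$ of Step 1. Lemma~\ref{lem:bounds}.ii gives $|\hat\Pi|\lesssim L\Lambda_u\tau^h$ and
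\[
|\Pi^u_If(\theta_u,c_u)-\hat\Pi|\lesssim L\Lambda_u^2\,\tau^{h-\delta}\big(|\theta_{s,u}-c_s\beta_{s,u}|+\tau^{H'}|c_{s,u}|\big).
\]
By \eqref{eq:chi} and \eqref{eq:controlled}, the hypotheses hold with exponents $h$ and $q=2h>1$, and with $K_1,K_2\lesssim L$. This proves (b) with $\kappa=\eps$.
\end{proof}

\section{Nonuniqueness below the threshold}\label{sec:sharp}

We work in case (R), with any $\delta\in(0,1)$. It suffices to treat $d=3$ and $m=2$: in higher dimensions, let $b$ be independent of the extra variables and pad it with zeros. We identify $\RR^2$ with $\mathbb C$, so that $\beta$ and $W$ are complex-valued. Coordinates in $\RR^3$ are denoted by superscripts.

\subsection{Construction of the coefficient}
Consider the bands $\Sigma_n=[z_n,z_n+4^{-n}]$, $n\geq1$, where $z_n\in[\frac1{2n+1},\frac1{2n}]$. They are disjoint and decrease to $0$, and $\Sigma_n$ is at distance $\gtrsim n^{-2}$ from the other bands.

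Let $\mathcal D_n$ be the set of the $2^n$ closed dyadic subintervals of $[0,T]$ of length $2^{-n}T$. Let $\mathcal E_n$ be the random set of the numbers $\min_Iw^3$ and $\max_Iw^3$, $I\in\mathcal D_n$. It has at most $2^{n+1}$ elements. Averaging over $z_n$, we find a deterministic choice of $z_n$ for which
\begin{equation}\label{eq:generic}
\PP(\mathcal E_n\cap\Sigma_n\ne\emptyset)\lesssim n^22^{-n}.
\end{equation}

Take smooth $\varphi_n:\RR\to[0,1]$, supported in $\Sigma_n$ and equal to $1$ on its middle third, with $\|\varphi_n\|_{C^k_b}\lesssim_k4^{nk}$. Let $\iota(n)\in\{1,2\}$ have the parity of $n$, and let $e_1,e_2$ be the first two basis vectors. Put $M_n=2^{n^2}$ and $a_n=2^{n^{3/2}}M_n^{-\alpha_c}$. Define
\begin{equation}\label{eq:b}
b_n(x)v=a_n\,\varphi_n(x^3)\operatorname{Re}\big(e^{\ii M_nx^{\iota(n+1)}}v\big)\,e_{\iota(n)},\qquad v\in\mathbb C.
\end{equation}
Thus $b_n$ moves the coordinate $\iota(n)$ by an amount depending on the coordinate $\iota(n+1)$, and acts only while $x^3\in\Sigma_n$.

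Functions in $C^k_b$ with $k>|\alpha|$ are multipliers of $C^\alpha_x$, so $\|b_n\|_\alpha\lesssim4^{nk}2^{n^{3/2}}M_n^{\alpha-\alpha_c}$. Hence $b^{(N)}:=\sum_{n\le N}b_n$ converges in $C^\alpha_x$ for every $\alpha<\alpha_c$. We let $b$ be the limit.

\subsection{Active intervals}
In this subsection we condition on $W'$, so that $w$ is fixed. Call $I\in\mathcal D_n$ \emph{active with label $n$} if $w^3(I)\cap\Sigma_n\neq\emptyset$. For such $I$ set
\[
\Xi_I=\int_I\varphi_n(w^3_r)\,e^{\ii M_nw_r^{\iota(n+1)}}\dd\beta_r.
\]

\begin{lem}\label{lem:active}
For almost every $w$ there is $n_*(w)<\infty$ such that, for all $n\geq n_*$:
\begin{itemize}
\item[i.] there is an active interval with label $n$, and during such an interval $w^3$ meets no other band;
\item[ii.] if $I=[s,t]$ is active with label $n$, then $\Xi_I=\Xi'_I+\int_Ik_I(v)\dd W_v$, where $\Xi'_I$ depends only on the increments of $W$ before $s$, the function $k_I$ is deterministic, and
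\begin{equation}\label{eq:variance}
4^{-n}a_n\|k_I\|_{L^2(I)}\geq1/M_{n-1}.
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
Almost surely $\max_{[0,T]}w^3>0$, and $w$ has the modulus of continuity
\begin{equation}\label{eq:levy}
|w_{s,t}|\le C(w)\,|t-s|^\delta\big(1+\big|\log|t-s|\big|\big)^{1/2}.
\end{equation}
Since the gaps between bands are polynomial in $n$, these facts give i. By \eqref{eq:generic} and the Borel--Cantelli lemma, we may also assume $\mathcal E_n\cap\Sigma_n=\emptyset$ for $n\geq n_*$.

Let $I=[s,t]$ be active with label $n$. The interval $w^3(I)$ meets $\Sigma_n$ and has no endpoint in it, so it contains $\Sigma_n$. In particular, $w^3$ visits the midpoint of $\Sigma_n$ during $I$. By \eqref{eq:levy}, for large $n$ there is an interval $I'\subset I$ of length $8^{-n/\delta}$ on which $\varphi_n(w^3)=1$.

Let $f$ be the integrand of $\Xi_I$, extended by zero outside $I$, and let $\kappa=H-1/2$. By \eqref{eq:MvN},
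\[
\Xi_I=\int_{-\infty}^tk_I(v)\dd W_v,\qquad k_I(v)=c_H\kappa\int_v^tf(r)(r-v)^{\kappa-1}\dd r.
\]
This gives the decomposition in ii. We bound $k_I$ from below by duality. For $\psi\in C_c^\infty((s,t))$, let $D^\kappa\psi$ be its left-sided Riemann--Liouville derivative. It vanishes before $s$, and $\psi(r)$ is a constant multiple of $\int_s^r(r-v)^{\kappa-1}D^\kappa\psi(v)\dd v$. By Fubini's and Plancherel's theorems,
\begin{equation}\label{eq:dual}
\Big|\int_If\psi\Big|\lesssim\|k_I\|_{L^2(I)}\|D^\kappa\psi\|_{L^2(\RR)}\lesssim\|k_I\|_{L^2(I)}\|\psi\|_{L^2}^{1-\kappa}\|\psi'\|_{L^2}^\kappa.
\end{equation}

Let $\bar w$ be a mollification of $w^{\iota(n+1)}$ at scale $\ell=(2^nM_n)^{-1/\delta}\le|I'|$. By \eqref{eq:levy}, for large $n$,
\[
M_n\|\bar w-w^{\iota(n+1)}\|_\infty\le1,\qquad M_n\|\bar w'\|_\infty\le1/\ell.
\]
Take $\psi=\phi\,e^{-\ii M_n\bar w}$, where $\phi\geq0$ is a fixed bump function rescaled to $I'$. Then
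\[
\operatorname{Re}\int_If\psi\geq\cos(1)\int\phi\gtrsim|I'|,\qquad\|\psi\|_{L^2}\lesssim|I'|^{1/2},\qquad\|\psi'\|_{L^2}\lesssim|I'|^{1/2}/\ell.
\]
So \eqref{eq:dual} gives $\|k_I\|_{L^2(I)}\gtrsim|I'|^{1/2}\ell^\kappa\geq C^{-n}M_n^{-\kappa/\delta}$, with $C=C(H,\delta)$. Since $\alpha_c+\kappa/\delta=1$, the left side of \eqref{eq:variance} is $\gtrsim2^{n^{3/2}}(4C)^{-n}/M_n$. For large $n$ this exceeds $2^{2n-1}/M_n=1/M_{n-1}$.
\end{proof}

Let $\theta^N$ and $\tilde\theta^N$ be the solutions of the YDE driven by $\Gamma^wb^{(N)}$ that start from $0$ and from $\pi M_N^{-1}e_{\iota(N+1)}$. Put $Z=\tilde\theta^N-\theta^N$.

\begin{prop}\label{prop:separation}
There is a constant $C$ such that, for all $N>n_0$,
\[
\PP\Big(\sup_{t\le T}|Z_t|<4^{-n_0}M_{n_0}^{-1}\Big)\le C2^{-n_0}+\PP(n_*>n_0).
\]
\end{prop}

\begin{proof}
Fix $w$ with $n_*\le n_0$, and consider the active intervals with labels in $[n_0,N]$. Two dyadic intervals are either nested or have disjoint interiors. Lemma~\ref{lem:active}.i excludes nesting of distinct active intervals. List them chronologically as $I_1,\dots,I_L$, with labels $n_1,\dots,n_L$, stopping at the first one with label $n_0$.

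The path $w^3$ is continuous and starts below all the bands, and it meets only one band during each $I_l$. Hence $n_1=N$ and $|n_{l+1}-n_l|\le1$. Moreover, before $I_L$ it meets no band $\Sigma_n$ with $n\le n_0$.

The third components of $\theta^N$ and $\tilde\theta^N$ vanish. Before $I_L$, both solutions are therefore constant outside the intervals $I_l$. During $I_l$ only $b_n$ with $n=n_l$ acts, so the coordinate $\iota(n+1)$ of each solution stays constant. Denoting these constants by $y$ and $\tilde y$, we see from \eqref{eq:b} that the increment of $Z^{\iota(n)}$ over $I_l$ equals
\begin{equation}\label{eq:kick}
a_n\operatorname{Re}\big((e^{\ii M_n\tilde y}-e^{\ii M_ny})\,\Xi_{I_l}\big).
\end{equation}

Let $E_l$ be the event that, at the left endpoint of $I_l$,
\[
\big|\exp\big(\ii M_{n_l}Z^{\iota(n_l+1)}\big)-1\big|\geq4^{-n_l}.
\]
The event $E_1$ is certain, by the choice of initial data. If $n_{l+1}=n_l$, then $E_{l+1}=E_l$.

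Suppose that $n_{l+1}=n_l\pm1$, so that $\iota(n_{l+1}+1)=\iota(n_l)$. Condition on the increments of $W$ before $I_l$; these determine $E_l$. By \eqref{eq:kick} and Lemma~\ref{lem:active}.ii, the value of $Z^{\iota(n_l)}$ at the end of $I_l$ is then Gaussian. On $E_l$, its standard deviation is at least $1/M_{n_l-1}\geq1/M_{n_{l+1}}$. A Gaussian variable of standard deviation at least $1$ has a density modulo $2\pi$ bounded by a universal constant. It follows that $\PP(E_l\setminus E_{l+1}\,|\,W')\lesssim4^{-n_{l+1}}$.

At most $2^n$ intervals have label $n$, so
\[
\PP(E_L^c\,|\,W')\lesssim\sum_{n\geq n_0}2^n4^{-n}\lesssim2^{-n_0}.
\]
On $E_L$ we have $M_{n_0}\sup_t|Z_t|\geq4^{-n_0}$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}}
\emph{Step 1: Compactness.} Fix $1/2<\rho<\min\{H',1/2+\delta\}$ and $\eta\in(\frac1{2\rho},1)$, and put $q=1/2+\eta\rho>1$. The solutions stay in the plane $\{y^3=0\}$. On this plane the fields $\Gamma^wb^{(N)}$ are $2\pi$-periodic, so local norms control global ones.

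Note that $\alpha_c+(H-\gamma)/\delta=1-(\gamma-1/2)/\delta$. Apply Corollary~\ref{cor:Gamma} once with $\gamma=\rho$ and once with $\gamma$ close to $1/2$. Along a subsequence, almost surely
\[
\Gamma^wb^{(N)}\to\Gamma^wb\quad\text{in }C^\rho_tL^\infty_x\cap C^{1/2}_tC^\eta_x\text{ on }\{y^3=0\}.
\]
Theorem~\ref{thm:young}.i gives $\sem{\theta^N}_\rho\le C(\omega)(1+\sem{\theta^N}_\rho^\eta)$. As $\eta<1$ and $\sem{\theta^N}_\rho<\infty$, there is an almost surely finite random variable $K$ such that, along the subsequence,
\begin{equation}\label{eq:compact}
\sem{\theta^N}_\rho\le K,\qquad|\theta^N_{s,t}-\Gamma^w_{s,t}b^{(N)}(\theta^N_s)|\le K|t-s|^q,
\end{equation}
and likewise for $\tilde\theta^N$. Both sequences are thus almost surely precompact for uniform convergence, and their limit points are solutions of the YDE driven by $\Gamma^wb$ starting from $0$.

\emph{Step 2: Proof of i.} By Proposition~\ref{prop:separation} and Fatou's lemma, with probability at least $1-C2^{-n_0}-\PP(n_*>n_0)$ we have $\|\tilde\theta^N-\theta^N\|_\infty\geq4^{-n_0}M_{n_0}^{-1}$ for infinitely many $N$ in the subsequence. On this event Step 1 yields two distinct solutions. Let $n_0\to\infty$.

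\emph{Step 3: Proof of ii.} By \eqref{eq:compact}, the laws of $(W,W',\Gamma^wb,K,\theta^N,\tilde\theta^N)$ are tight for locally uniform convergence. Let $(W,W',\Gamma^wb,K,\theta,\tilde\theta)$ realise a weak limit point. The joint law of the first four components does not depend on $N$, so $\Gamma^wb$ and $K$ remain the same functions of $(W,W')$.

In \eqref{eq:compact} we may replace $b^{(N)}$ by $b$, at the cost of an error that tends to $0$ almost surely, uniformly in $s,t$. Hence $\theta$ and $\tilde\theta$ are solutions starting from $0$. The increments of $(W,W')$ after time $t$ are independent of $(W,W',\theta^N,\tilde\theta^N)$ up to time $t$, and this independence passes to the limit. So $(W,W')$ is a Brownian motion for the filtration generated by $(W,W',\theta,\tilde\theta)$. Finally, Proposition~\ref{prop:separation} and the portmanteau theorem give $\PP(\theta=\tilde\theta)\le C2^{-n_0}+\PP(n_*>n_0)$ for every $n_0$. This probability is therefore zero.\qed

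\section{Concluding remarks}\label{sec:concl}

For $\delta\le H$, $d\geq3$ and $m\geq2$, Theorems~\ref{thm:fbm} and \ref{thm:sharp} identify $\alpha_c$ as the threshold for both path-by-path and pathwise uniqueness in \eqref{eq:SDE}. It lies strictly above the scaling exponent $1-H/\delta$. In Corollary~\ref{cor:Gamma}, it is the value of $\alpha$ at which $\Gamma^wb$ reaches one space derivative at time regularity $1/2$.

The proof of Theorem~\ref{thm:analytic} uses $b$ and $w$ only through the field $T^wb$. It therefore applies unchanged to time-dependent coefficients whose averaged field satisfies \eqref{eq:spaces} and \eqref{eq:exponents}.

Several cases are not settled here. For $\delta>H$ the counterexample remains valid, but we do not prove wellposedness down to $\alpha_c$: the solution can then be rougher than $w$, and our proof of \eqref{eq:controlled} no longer applies. We do not treat the endpoint $\alpha=\alpha_c$, nor optimality when $d\le2$ or $m=1$. We also do not know whether the lower bound on $\nu$ in Theorem~\ref{thm:nu} is needed for general deterministic perturbations.

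\end{document}
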